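\documentclass{article}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HIw}{H^1_{\mathrm{Iw}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\vol}{vol}
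\DeclareMathOperator{\Log}{Log}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\title{Infinite-slope $p$-adic $L$-functions and local zeta elements for $\GL_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_3(\A_\Q)$. Loeffler--Williams and Dimitrakopoulou--Rockwood interpolate its critical values in the left half of the critical strip using a $P_1$-refinement of small slope. We assume instead near-ordinarity at the other maximal parabolic, with an arbitrary, possibly supercuspidal, $\GL_2$-component. We show that the critical values are then interpolated by a unique class in the Iwasawa cohomology of a unique two-dimensional de Rham representation. This gives a pair of bounded $p$-adic $L$-functions. Where the finite-slope distribution also exists, we decompose it in terms of this pair and show that its growth order is optimal.
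\end{abstract}

\section{Introduction}

Fix a prime $p$ and a regular algebraic cuspidal automorphic representation (RACAR) $\Pi$ of $\GL_3(\A_\Q)$, of weight $\lambda=(a,0,-a)$ and central character $\omega$. For a Dirichlet character $\eta$ of $p$-power conductor, the critical values in the left half of the critical strip are the $L(\Pi\times\eta,-j)$ with $0\le j\le a$ and $(-1)^j=\omega\eta(-1)$. Their $p$-adic behaviour depends on the refinements of $\Pi_p$. Let $P_1$ and $P_2$ be the standard parabolics with Levi factors $\GL_1\times\GL_2$ and $\GL_2\times\GL_1$. A $P_i$-refinement is an irreducible subrepresentation $\sigma\times\sigma'$ of the normalised Jacquet module $J_{P_i}(\Pi_p)$, and its normalised slope is $h=v_p(p^{a+1}\omega_\sigma(p))\in[0,2a+2]$. It is \emph{nearly ordinary} if $h=0$ and has \emph{small slope} if $h<a+1$. Given a nearly ordinary $P_1$-refinement, Loeffler--Williams \cite{LW} interpolate these values by a measure, as conjectured by Coates--Perrin-Riou and Panchishkin. Given a regular $P_1$-refinement of small slope, Dimitrakopoulou--Rockwood \cite{DR} interpolate them by a unique distribution $L_p^-$ of growth $O(\log_p^h)$.

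The conjectures of Kato and Perrin-Riou (see \cite{Kato,PR}) predict more. Whatever $\Pi_p$ is, the critical values should come from a class in Iwasawa cohomology. Such a class is a bounded object, and it makes sense even when there is no useful Hecke eigenvalue at $p$. In this paper we construct a local class of this kind when $\Pi$ has a nearly ordinary $P_2$-refinement $\sigma\times\theta$. In \cite{LW,DR} this hypothesis gives information only about the \emph{right} half of the critical strip. If $\sigma$ is supercuspidal, then $\Pi_p$ has infinite slope for the Borel subgroup and its only $P_1$-refinement has $h=2a+2$. No distribution of that order is determined by the critical values.

We need some notation. For a rational function $R(s)$ of $p^{-s}$ and $0\le j\le a$, put
\[
\cI_{\eta,j}(R)=\begin{cases}
e_\infty(-j)\,\displaystyle\lim_{s\to-j}R(s)\,\frac{L^{(p)}(\Pi\times\eta,s)}{\Omega}&\text{if }(-1)^j=\omega\eta(-1),\\
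0&\text{otherwise.}\end{cases}
\]
Here $e_\infty(-j)=2(2\pi i)^{j-a-1}(a-j)!$ is the Coates--Perrin-Riou factor at infinity, and $\Omega\in\C^\times$ is a period fixed in Section \ref{sec:ev}. Consider the locally algebraic representation
\[
\pi=\pi^\infty\otimes\Sym^a,\qquad \pi^\infty=\sigma\otimes|\det|^{-1/2},
\]
of $\GL_2(\Qp)$. We give $\Sym^a$ the basis $v_j=e_1^j(-e_2)^{a-j}$ and realise $\pi^\infty$ in its Kirillov model. A function $\xi\in\pi^\infty$ has \emph{type $\eta$} if $\xi(bt)=\eta(b)\xi(t)$ for $b\in\Zp^\times$. Its Mellin transform is
\[
M(\xi,\eta,s)=\int_{\Qp^\times}\xi(t)\hat\eta_p(t)|t|^s\,d^\times t .
\]
For instance, $\xi_\eta=\eta\cdot\one_{\Zp^\times}$ has type $\eta$ and Mellin transform $1$. Finally, the $p$-adic local Langlands correspondence attaches a Banach representation $\bB(V)$ of $\GL_2(\Qp)$ to each absolutely irreducible two-dimensional representation $V$ of $\mathrm{Gal}(\overline\Q_p/\Qp)$. It identifies $\HIw(\Qp,V)$ with the continuous linear forms on $\bB(V)$ that are invariant under $\diag(p,1)$ (see Section \ref{sec:gl2}). Our main result is the following.

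\begin{theoremA}
Suppose that $\Pi$ has a nearly ordinary $P_2$-refinement $\sigma\times\theta$ and no nearly ordinary $P_1$-refinement. Then there are an absolutely irreducible two-dimensional de Rham representation $V$, an embedding $\pi\hookrightarrow\bB(V)$ and a class $\bz_\Pi\in\HIw(\Qp,V)$ such that
\[
\langle\bz_\Pi,\ \xi\otimes v_j\rangle=\cI_{\eta,j}\big(M(\xi,\eta,s)\big)
\]
for all $\eta$ of $p$-power conductor, all $\xi$ of type $\eta$ and all $0\le j\le a$. This property determines $V$ up to isomorphism, and it determines $\bz_\Pi$ once the embedding is fixed.
\end{theoremA}

The excluded case, where $\Pi$ is also $P_1$-nearly ordinary, is the one treated in \cite{LW}. For supercuspidal $\sigma$, the $V$ with $\pi\subset\bB(V)$ are parametrised by a projective line of Hodge filtrations. Theorem A says that the complex $L$-values single out one point of this line.

\begin{remark}
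Colmez's theory of the Kirillov model expresses $\langle\bz_\Pi,\xi_\eta\otimes v_j\rangle$ through the dual exponential of the specialisation of $\bz_\Pi$ at $\eta x^j$; see \cite[Ch.~VI]{Col3} and \cite{EPW}. So $\bz_\Pi$ is an analogue of the localisation at $p$ of Kato's zeta element. The proofs do not use this interpretation.
\end{remark}

The module $\HIw(\Qp,V)$ is free of rank two over the algebra $\Lambda$ of bounded measures on $\Zp^\times$. Choose a basis and write $\bz_\Pi=L_p^\sharp\,\bz^\sharp+L_p^\flat\,\bz^\flat$ with $L_p^\sharp,L_p^\flat\in\Lambda$.

\begin{theoremB}
Keep the hypotheses of Theorem A.
\begin{enumerate}
\item For all $\eta$ and $0\le j\le a$ we have
\[
\cI_{\eta,j}(1)=\sum_{\bullet\in\{\sharp,\flat\}}\langle\bz^\bullet,\xi_\eta\otimes v_j\rangle\int_{\Zp^\times}\eta^{-1}(x)x^{-j}\,dL_p^\bullet(x).
\]
\item Let $L_p^-$ be the distribution attached to an unramified $P_1$-refinement of small slope $h$. There are distributions $\ell^\sharp,\ell^\flat$ of order $h$, depending only on local data at $p$, such that
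\[
L_p^-=\ell^\sharp*L_p^\sharp+\ell^\flat*L_p^\flat .
\]
\item On each component of weight space of sign $\omega(-1)$, the distribution $L_p^-$ is not $O(\log_p^{h'})$ for any $h'<h$. In particular it is unbounded there.
\end{enumerate}
\end{theoremB}

Part (3) shows that the growth order in \cite[Theorem A]{DR} is optimal for these $\Pi$. This agrees with the expectation of \cite[\S1.1]{LW} that $L_p^-$ is bounded only in the nearly ordinary case.

\begin{remark}\label{rem:wt0}
In weight $a=0$, and for all but finitely many $p$, Theorems A and B apply to \emph{every} non-ordinary case of \cite[Theorem A]{DR}. Indeed, suppose that $\Pi_p$ is unramified, with Satake parameters $\alpha_i$, and that $p$ is unramified in the field of rationality. The Newton polygon of $\prod_i(X-p\alpha_i)$ has integral vertices, and its slopes add up to $3$. If one slope lies in $(0,1)$, the slopes must therefore be $\frac12,\frac12,2$. This is the hypothesis of Theorem A.
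\end{remark}

The first half of our construction needs no hypothesis at $p$. It gives the following congruences for every $\Pi_p$, including supercuspidal ones.

\begin{theoremC}
For any $\Pi$ and $p$ there are measures $\vartheta_n$ on $\Zp^\times$, for $n\ge1$, bounded independently of $n$, such that
\[
\int_{\Zp^\times}\eta^{-1}(x)x^{-j}\,d\vartheta_n(x)=p^{n(a-j)}\,G(\eta^{-1})\,\cI_{\eta,j}(1)
\]
for all $\eta$ of conductor $p^n$ and all $0\le j\le a$. Here $G(\eta^{-1})$ is the Gauss sum.
\end{theoremC}

\begin{remark}
These results fall short of the full conjecture in two ways. First, we do not construct a zeta element when $\Pi$ is nearly ordinary for neither parabolic. Second, we do not prove that $V$ is, up to twist, a subquotient of the restriction to $\mathrm{Gal}(\overline\Q_p/\Qp)$ of the Galois representation attached to $\Pi$.
\end{remark}

\subsection{Outline of the construction}

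The constructions of \cite{LW,DR} push Eisenstein classes forward from $\GL_2$ and pair them with a $U_p$-eigenclass. We choose no eigenclass. Instead we turn the Eisenstein classes into one continuous linear form $\Ev$, defined on the invariants of completed cohomology under a two-dimensional compact group $Q$. It is invariant under a Hecke operator $F$. On locally algebraic vectors it is a critical value times a double Mellin transform of a Whittaker function.

Under the hypothesis of Theorem A, the closure $\cE$ of $\pi$ in the $P_2$-ordinary part of completed cohomology is an admissible unitary representation of $\GL_2(\Qp)$. Global multiplicity one shows that $\cE$ has only scalar endomorphisms, and results of Pa\v{s}k\={u}nas and Tung then force $\cE=\bB(V)$. We map $\cE$ to the $Q$-invariants so that $\diag(p,1)$ corresponds to $F$. The pullback of $\Ev$ is $\bz_\Pi$.

Several of these ideas come from earlier work. Emerton \cite{Em05} constructed the $p$-adic $L$-functions of modular forms from a linear form on completed cohomology. Colmez--Wang \cite{CW} and Emerton--Pollack--Weston \cite{EPW} read this form as a local Iwasawa class. For $\GL_3$ in weight zero, Barrera Salazar--Graham--Williams \cite{BGW} pair completed cohomology with Siegel units modulo powers of $p$, and our $\Ev$ is a version of their evaluation map. Breuil--Ding \cite{BD} apply the correspondence for $\GL_2(\Qp)$ to ordinary parts in higher rank. Decompositions like Theorem B(2) go back to Pollack \cite{Po}, Sprung \cite{Sp} and Lei--Loeffler--Zerbes \cite{LLZ}. Their methods, applied to two of the distributions of \cite{DR}, should give another route to B(2) for unramified regular $\sigma$. Iwasawa classes were used as $p$-adic $L$-functions of infinite slope for $\GL_2$ by Rodrigues Jacinto \cite{RJ}.

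\subsection{Structure of the paper}

Sections \ref{sec:groups}--\ref{sec:lss} set up the algebraic, automorphic and cohomological objects. Section \ref{sec:eis} states the results on Eisenstein classes and Rankin--Selberg integrals that we take from \cite{LW}. In Section \ref{sec:ev} we construct $\Ev$, prove Theorem C and recover the finite-slope distributions. Section \ref{sec:gl2} concerns $\GL_2(\Qp)$, and Section \ref{sec:zeta} proves Theorems A and B. Section \ref{sec:dual} treats the right half of the critical strip.

\subsection*{Notation}

We allow $p=2$. We fix an isomorphism $\C\cong\overline\Q_p$ and a finite extension $L/\Qp$ with ring of integers $\cO$, which we enlarge when necessary. Smooth representations are given models over $L$, and $L$-linear maps are extended $\overline\Q_p$-linearly without comment. Haar measures give volume one to $\Zp$, $\Zp^\times$ and $\GL_2(\Zp)$. Induction is unnormalised.

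\section{Algebraic groups and representations}\label{sec:groups}

\subsection{Algebraic groups}

Let $G=\GL_3$. Write $P_i=M_iN_i$, let $\bar P_i$ be the opposite parabolic, and let $n_{kl}(x)$ be the elementary matrix with entry $x$ in position $(k,l)$. Put $\tau=\diag(p,1,1)$ and $\langle b\rangle=\diag(b,1,1)$ for $b\in\Zp^\times$, and define
\[
Q=\{\diag(b,b,1)\,n_{13}(y):b\in\Zp^\times,\ y\in\Zp\},\qquad F=\sum_{y=0}^{p-1}n_{13}(y)\,\tau .
\]
The $Q$-invariants of any representation of $G(\Qp)$ are preserved by $\langle b\rangle$, by $n_{12}(x)$, and by $F$, which acts on them as $[Q\tau Q]$. On these invariants we have
\begin{equation}\label{eq:comm}
F\langle b\rangle=\langle b\rangle F,\qquad F\,n_{12}(x)=n_{12}(px)\,F .
\end{equation}

Let $H=\GL_2\times\GL_1$, embedded in $G$ by $\iota(g,z)=\diag(g,z)$, with characters $\nu_1=\det(g)/z$ and $\nu_2=z$. Put
\[
Q_H=\left\{\left(\begin{psmallmatrix}*&*\\0&1\end{psmallmatrix},*\right)\right\}\subset H(\Zp),\qquad
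w_0=\begin{psmallmatrix}1&&\\&&-1\\&1&\end{psmallmatrix}\in G(\Zp).
\]
Then $w_0$ commutes with $\tau$ and $\langle b\rangle$, and $w_0Qw_0^{-1}=\iota(Q_H\cap\ker\nu_1)$.

\subsection{Representations}

Let $V_\lambda$ be the space of regular functions on $G$ that transform by $\lambda$ under left translation by the lower triangular Borel subgroup, with $G$ acting by right translation. Let $r_1,r_2,r_3$ be the entries of the first row, and let $m_{kl}$ be the minor formed from rows $1,2$ and columns $k,l$. For a polynomial $f(x)$ of degree at most $a$, put
\[
v(f)=f(-r_2/r_1)\,r_1^a\,(m_{13}/\det)^a\in V_\lambda .
\]
This vector is fixed by $Q$, and
\begin{equation}\label{eq:vf}
n_{12}(b)\,v(f)=v(f(x-b)),\qquad \diag(t,1,1)\,v(f)=t^a\,v(f(x/t)).
\end{equation}
The group $Q_H$ acts on $w_0v(x^{a-j})$ by $\nu_1^j$. If $u=w_0n_{12}(1)$, the restriction of $w_0v(x^{a-j})$ to $M_1u^{-1}$ is independent of $j$. So, up to one common scalar, these are the normalised branching vectors $f^{a,j}$ of \cite[\S2.4]{DR}.

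Restriction of functions to $M_2$ is a $\bar P_2$-equivariant map $V_\lambda\to\Sym^a\boxtimes z^{-a}$, under which $r_1,r_2$ correspond to $e_1,e_2$. It is bijective on the $N_2$-invariants, which are spanned by the $r_1^jr_2^{a-j}(m_{12}/\det)^a$. For $n=n_{13}(y)n_{23}(x)$ we have $m_{13}(\diag(g,z)n)=x\det g$. Hence
\begin{equation}\label{eq:restr}
\big(n\cdot v(X^{a-j})\big)\big|_{M_2}=x^a\,v_j ,
\end{equation}
where we have written $X$ for the polynomial variable.

\section{Automorphic representations}\label{sec:auto}

\subsection{Characters and Whittaker models}

We use the conventions of \cite{LW}. A Dirichlet character $\chi$ has an associated Hecke character $\hat\chi$. For $\eta$ of $p$-power conductor, $\hat\eta_p(p)=1$ and $\hat\eta_p(b)=\eta(b)^{-1}$ for $b\in\Zp^\times$. The additive character $\be$ of $\Qp$ sends $p^{-n}$ to $e^{2\pi i/p^n}$, and $\hat\phi(t)=\int\phi(x)\be(tx)\,dx$. For an upper unipotent matrix $n$, we write $\be(n)$ for the value of $\be$ on the sum of the superdiagonal entries. We identify $\Pi_f=\Pi^p\otimes\Pi_p$ with its Whittaker model.

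\begin{definition}
A vector $W\in\Pi_p$ has \emph{type $\eta$} if it is fixed by $Q$ and $\langle b\rangle W=\eta(b)W$ for all $b\in\Zp^\times$. For such $W$, and an auxiliary Dirichlet character $\eta_2$ unramified at $p$, put
\[
Y(W,\eta,s,s')=\iint W(\diag(t_1t_2,t_2,1))\,\hat\eta_p(t_1)|t_1|^{s-1}\,\hat\eta_{2,p}(t_2)|t_2|^{s'-1}\,d^\times t_1\,d^\times t_2 .
\]
This converges when $s$ and $s'$ have large real part, and is a rational function of $p^{-s}$ and $p^{-s'}$.
\end{definition}

We choose $\eta_2$ as follows. Let $\ell$ be a prime larger than $p$, $3$ and the conductor of $\Pi$, and let $q$ be a prime factor of $(p^\ell-1)/(p-1)$. Then $p$ has order $\ell$ modulo $q$. Let $\eta_2$ be a character modulo $q$ whose order is the exact power of $\ell$ dividing $q-1$. It is even, and $\eta_2(p)$ has order $\ell$. The local factors
\begin{equation}\label{eq:gammas}
\gamma\big(\Pi_p\times(\hat\omega_p\hat\eta_{2,p})^{-1},1\big)\qquad\text{and}\qquad\gamma(\omega_\sigma\hat\eta_{2,p},0),
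\end{equation}
where $\sigma\times\theta$ runs over the $P_2$-refinements, are non-zero rational functions of $\eta_2(p)$. We take $\ell$ so large that they are all finite and non-zero.

\subsection{Refinements}

For a $P_i$-refinement $\sigma\times\sigma'$, let $\varrho=\delta_{\bar P_i}^{1/2}(\sigma\times\sigma')$. Thus $\varrho=\sigma|\cdot|^{-1}\boxtimes\sigma'|\det|^{1/2}$ if $i=1$, and $\varrho=\sigma|\det|^{-1/2}\boxtimes\sigma'|\cdot|$ if $i=2$. For a compactly supported function $\phi$ on $N_i(\Qp)$ and a vector $e$, let $[\phi,e]$ be the section of the representation induced from $\bar P_i$ which is supported on $\bar P_iN_i$ and equals $\phi(n)e$ at $n\in N_i$. For $m\in M_i$ we have
\begin{equation}\label{eq:levi}
m\,[\phi,e]=[\phi(m^{-1}\,\cdot\,m),\,me].
\end{equation}

\begin{lemma}\label{lem:jacquet}
The representation $\varrho$ is generic, and $\Hom_{G(\Qp)}(\Ind_{\bar P_i}^G\varrho,\Pi_p)$ is one-dimensional. Given a non-zero Whittaker functional $\mathrm{wh}$ on $\varrho$, this space has a basis $\cJ$ with
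\[
\cJ([\phi,e])(1)=\mathrm{wh}(e)\int_{N_i}\phi(n)\be(n)^{-1}\,dn .
\]
\end{lemma}

\begin{proof}
The space is non-zero by the second adjunction. Composition with $W\mapsto W(1)$ embeds it in the space of Whittaker functionals on the induced representation. By Rodier's theorem \cite[\S1]{CS}, these correspond bijectively, through the displayed integral, to Whittaker functionals on $\varrho$. The latter space has dimension at most one.
\end{proof}

\subsection{The Coates--Perrin-Riou factor at $p$}

Let $\chi$ be an unramified character of $\Qp^\times$ with $\chi(p)=\alpha_p$, and let $\phi_\eta=\eta^{-1}\one_{\Zp^\times}$. If $\eta$ has conductor $p^n>1$, then $\hat\phi_\eta$ is supported on $p^{-n}\Zp^\times$ and $\hat\phi_\eta(b/p^n)=p^{-n}\eta(b)G(\eta^{-1})$. Also $\hat\phi_1=\one_{\Zp}-p^{-1}\one_{p^{-1}\Zp}$. Therefore
\begin{equation}\label{eq:ep}
M(\chi\hat\phi_\eta,\eta,s)=e_p(\eta,s):=\begin{cases}G(\eta^{-1})(p^{1-s}\alpha_p)^{-n}&\text{if }\eta\neq1,\\[2pt]
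\dfrac{1-p^{s-1}\alpha_p^{-1}}{1-p^{-s}\alpha_p}&\text{if }\eta=1.\end{cases}
\end{equation}
When $\chi$ is the $\GL_1$-component of a $P_1$-refinement, this is the modified Euler factor of \cite{LW,DR}.

\section{Locally symmetric spaces and cohomology}\label{sec:lss}

\subsection{Completed cohomology for $\GL_3$}

Fix a neat tame level $K^p$, small enough to fix the test vectors of Section \ref{sec:eis}. For $K\subset G(\Qp)$ open and compact, let
\[
Y(K)=G(\Q)\backslash G(\A)/K^pK\,\mathrm{SO}_3(\R)\R_{>0}.
\]
This is a five-dimensional manifold with the homotopy type of a three-dimensional complex, so its compactly supported cohomology vanishes in degrees $0$ and $1$. Put
\[
\tilde H^\circ=\varprojlim_r\varinjlim_KH^2_c(Y(K),\cO/p^r),\qquad\tilde H=\tilde H^\circ[1/p].
\]
By \cite[\S2.2]{Em06}, $\tilde H$ is an admissible unitary Banach representation of $G(\Qp)$. Because the lower degrees vanish, the spectral sequence given there yields a Hecke-equivariant isomorphism
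\begin{equation}\label{eq:alg}
\varinjlim_KH^2_c(Y(K),V_\lambda^\vee)\cong\varinjlim_K\Hom_K(V_\lambda,\tilde H).
\end{equation}
The image of an integral class sends an integral vector $v$, modulo $p^r$, to the contraction of the class with the section defined by $v$ at deep enough level.

Following \cite{BGW}, let $B$ be the space of maps $(\Pi^p)^{K^p}\to\tilde H$ that commute with the Hecke algebra of $K^p$.

\begin{lemma}\label{lem:B}
The space $B$ is an admissible unitary Banach representation of $G(\Qp)$ containing $\Pi_p\otimes V_\lambda$. For every smooth representation $I$ we have $\Hom_{G(\Qp)}(I\otimes V_\lambda,B)=\Hom_{G(\Qp)}(I,\Pi_p)$.
\end{lemma}

\begin{proof}
The space $B$ is a closed subrepresentation of a finite sum of copies of $\tilde H$. By strong multiplicity one, the Hecke eigenvalues of $\Pi$ occur neither in the boundary cohomology nor in any other cuspidal representation. The relative Lie algebra cohomology of $\Pi_\infty\otimes V_\lambda^\vee$ is one-dimensional in degree $2$. So \eqref{eq:alg} gives $\varinjlim_K\Hom_K(V_\lambda,B)\cong\Pi_p$, and the lemma follows.
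\end{proof}

We fix this isomorphism, and write $\mathrm{cl}(W)$ for the cohomology class attached to $W\in\Pi_f^{K^p}$.

\subsection{The spaces for $H$}

Fix an open compact subgroup $U^p\subset\iota^{-1}(K^p)$ of $H(\A_f^p)$ which is killed by $\hat\eta_2\circ\nu_2$ and fixes the Schwartz functions of Section \ref{sec:eis}. For $U\subset H(\Qp)$ open and compact, let
\[
\tilde Y(U)=H(\Q)^+\backslash H(\R)^+\times H(\A_f)/U^pU\,\mathrm{SO}_2(\R)\R_{>0},
\]
where $\R_{>0}$ is embedded as scalars in $G(\R)$. This oriented three-manifold is the product of a line and a finite union of open modular curves. The map $\iota:\tilde Y(U)\to Y(K)$ is proper when $\iota(U)\subset K$. Put
\[
\mathcal H_r=\varinjlim_UH^2_c(\tilde Y(U),\cO/p^r).
\]
Again $H^0_c$ and $H^1_c$ vanish, so the Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:HS}
\mathcal H_r^U=H^2_c(\tilde Y(U),\cO/p^r).
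\end{equation}

For $g\in H(\A_f)$ put $\nu(g)=\|\nu_1(g)\|\,\nu_1(g_p)\in\Zp^\times$. This function is left invariant under $H(\Q)^+$ and right invariant under $U^p$ and $\tau$. It satisfies $\nu(gk)=\nu(g)\nu_1(k)$ for $k\in H(\Zp)$, and $\hat\eta\circ\nu_1=\eta^{-1}\circ\nu$. Locally constant functions of $\nu$ act on $\mathcal H_r$ by multiplication.

\section{Eisenstein classes and Rankin--Selberg integrals}\label{sec:eis}

This section recalls results from \cite[\S\S5--9]{LW}. They are summarised, in the normalisations that we use, in \cite[\S\S5, 7, 8]{DR}.

\subsection{Eisenstein classes}

For $t\ge1$, let $\Phi_t$ be the characteristic function of $(0,1)+p^t\Zp^2$, and let $U_t\subset H(\Zp)$ be the group of elements congruent modulo $p^t$ to an element of $Q_H$. Let $\Phi^p$ be a $\Z$-valued Schwartz function on $(\A_f^p)^2$. Be\u{\i}linson's Eisenstein symbol is $\GL_2(\A_f)$-equivariant in the Schwartz function. Applied to $\Phi^p\Phi_t$ and pulled back, it gives classes
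\[
\Eis^j_{\Phi^p,t}\in H^1(\tilde Y(U_t),V_{(0,-j)}),\qquad j\geq 0,
\]
where $V_{(0,-j)}$ is the representation of $\GL_2$ of highest weight $(0,-j)$. Let $c>1$ be prime to $6p$ and to the tame level. Applying $c^2-c^{-j}\diag(c,c)^{-1}$, with the matrix taken away from $c$, gives the images of integral classes ${}_c\!\Eis^j_{\Phi^p,t}$. Kings' interpolation theorem \cite{Ki} implies that
\begin{equation}\label{eq:kings}
{}_c\!\Eis^j_{\Phi^p,t}\equiv{}_c\!\Eis^0_{\Phi^p,t}\cup\,\epsilon_j\pmod{p^t},
\end{equation}
where $\epsilon_j$ is the standard highest weight vector.

\begin{lemma}\label{lem:eis}
The classes ${}_c\!\Eis^0_{\Phi^p,t}$ are compatible under the trace maps as $t$ varies, and are fixed by $[U_t\tau^{-1}U_t]$.
\end{lemma}

\begin{proof}
Since $H^1(-,\Zp)$ is torsion-free, it suffices to check the same statements for $\Phi_t$. The $p^2$ translates of $\Phi_{t+1}$ under $U_t/U_{t+1}$ add up to $\Phi_t$. The function $\tau^{-1}\Phi_t$ is the characteristic function of $p^{t+1}\Zp\times(1+p^t\Zp)$. The operator $[U_t\tau^{-1}U_t]$ sums its translates by $\begin{psmallmatrix}1&0\\p^ty&1\end{psmallmatrix}$ for $0\le y<p$, and this sum is $\Phi_t$.
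\end{proof}

\subsection{The global integral}

Let $\mathrm{br}_j:V_{(0,-j)}\to V_\lambda\otimes\nu_1^{-j}$ be the $H$-equivariant map sending $\epsilon_j$ to $w_0v(x^{a-j})$. The function $\nu^{-j}$ is a global section of the local system attached to $\nu_1^j$. Choose finitely many pairs $(W_i^p,\Phi_i^p)$, with $W_i^p\in\Pi^p$, whose normalised Rankin--Selberg integrals away from $p\infty$ add up to $1$, as in \cite[\S9]{DR}. For $W\in\Pi_p$ of type $\eta$ and $t$ large, put
\[
\mathcal P_{\eta,j}(W)=\sum_i\int_{\tilde Y(U_t)}(\hat\eta\circ\nu_1)(\hat\eta_2\circ\nu_2)\cdot\iota^*\mathrm{cl}(W_i^p\otimes w_0W)\cup\nu^{-j}\,\mathrm{br}_j\big(\Eis^j_{\Phi_i^p,t}\big).
\]
Let $Z(W',\Phi;s,s')$ be the local Rankin--Selberg integral at $p$ of \cite[\S8]{LW}, for the characters $\chi_1=\hat\eta_p$ and $\chi_2=\hat\omega_p\hat\eta_p\hat\eta_{2,p}$. We use the variables $s=s_1+s_2-\frac12$ and $s'=s_2-s_1+\frac12$.

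\begin{theorem}[Loeffler--Williams]\label{thm:LW}
\leavevmode
\begin{enumerate}
\item There is $C\in\C^\times$, independent of $W$, $\eta$, $j$ and $t$, such that
\[
\mathcal P_{\eta,j}(W)=C\,e_\infty(-j)\lim_{s\to-j}L^{(p)}(\Pi\times\eta,s)\,\frac{Z(w_0W,\Phi_t;s,0)}{\vol(U_t)}
\]
if $(-1)^j=\omega\eta(-1)$. Otherwise $\mathcal P_{\eta,j}(W)=0$.
\item Replacing $\Eis^j$ by ${}_c\!\Eis^j$ multiplies $\mathcal P_{\eta,j}(W)$ by $c^2-c^{-j}(\omega\eta\eta_2)(c)^{-1}$.
\item Let $f^\Phi(g)=|\det g|^{s_2}\int\Phi((0,x)g)\chi_2(x)|x|^{2s_2}d^\times x$, and let $N$ be the upper unipotent subgroup of $\GL_2(\Qp)$. As rational functions,
\[
\gamma(\Pi_p\times\chi_1\chi_2^{-1},1-s')\,Z(W',\Phi;s,s')=\int_{N\backslash\GL_2(\Qp)}W'(w_0^{-1}\iota(g,1))\,f^\Phi(g)\,\chi_1(\det g)|\det g|^{s_1-\frac12}\,dg .
\]
\end{enumerate}
\end{theorem}

Part (1) combines the unfolding in \cite[\S7]{LW} with the determination of the archimedean factor in \cite[\S9]{LW}. The unfolding is written there for one particular vector at $p$, but uses only its level. The constant $C$ contains $L^{(p)}(\Pi\times(\omega\eta_2)^{-1},1)$, which is non-zero by \cite{JS}. Part (2) is the central character calculation of \cite[\S6]{LW}. Part (3) is the relation between the two local zeta integrals of \cite[\S8]{LW}.

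\begin{lemma}\label{lem:torus}
If $W$ has type $\eta$ and $t$ is large, the integral in (3) for $(w_0W,\Phi_t)$ equals $\vol(U_t)\,Y(W,\eta,s,s')$.
\end{lemma}

\begin{proof}
For $k\in\GL_2(\Zp)$, the value $f^{\Phi_t}(k)$ is $\vol(1+p^t\Zp)\chi_2(k_{22})^{-1}$ if $p^t\mid k_{21}$, and is zero otherwise. If $p^t\mid k_{21}$, then $\iota(k,1)$ multiplies $w_0W$ by $\chi_2(k_{22})\chi_1(\det k)^{-1}$. By the Iwasawa decomposition the integral is therefore $\vol(U_t)$ times
\[
\iint W(\diag(a_1,1,a_2))\,|a_1/a_2|^{s_2-1}\chi_2(a_2)^{-1}\chi_1(a_1a_2)|a_1a_2|^{s_1-\frac12}\,d^\times a_1\,d^\times a_2 .
\]
Now put $a_1=t_1$ and $a_2=t_2^{-1}$, and use the central character.
\end{proof}

\section{Constructing the linear form}\label{sec:ev}

\subsection{The construction}

We define the period by $\Omega=C^{-1}\gamma(\Pi_p\times(\hat\omega_p\hat\eta_{2,p})^{-1},1)$. It is finite and non-zero by \eqref{eq:gammas}.

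\begin{theorem}\label{thm:ev}
For any $\Pi$ and $p$ there is a continuous linear form $\Ev:B^Q\to L$ such that $\Ev\circ F=\Ev$ and
\[
\Ev\big(W\otimes v(x^{a-j})\big)=\cI_{\eta,j}\big(Y(W,\eta,s,0)\big)
\]
for all $\eta$, all $W\in\Pi_p$ of type $\eta$ and all $0\le j\le a$.
\end{theorem}

\begin{proof}
Choose $c$ prime to the tame level, congruent to $1$ modulo $6p$ and modulo the conductor of $\omega$, and a primitive root modulo $q$.

\emph{Step 1: definition.} Let $w\in(\tilde H^\circ)^Q$, and let $y\in\mathcal H_r$ be the reduction of $\iota^*(w_0w)$. It is fixed by the normal subgroup $Q_H\cap\ker\nu_1$ of $Q_H$. For $t$ large, put
\[
y^\natural=\sum_{b\in(\Z/p^t)^\times}\one_{\{\nu\equiv b\bmod p^t\}}\cdot\langle b\rangle^{-1}y .
\]
This does not depend on $t$. It is fixed by $Q_H\cap\ker\nu_1$, and each $\langle b'\rangle$ permutes the terms of the sum. So $y^\natural$ is fixed by $Q_H$, hence by $U_t$ for large $t$. By \eqref{eq:HS} we may form
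\[
\Ev_{i,r}(w)=\int_{\tilde Y(U_t)}(\hat\eta_2\circ\nu_2)\cdot y^\natural\cup{}_c\!\Eis^0_{\Phi_i^p,t}\in\cO/p^r .
\]
This is independent of $t$ by Lemma \ref{lem:eis} and the projection formula. It is compatible with change of $r$, so we obtain a bounded linear form $\Ev_i$ on $\tilde H^Q$. For $\beta\in B^Q$ put ${}_c\!\Ev(\beta)=\sum_i\Ev_i(\beta(W_i^p))$.

\emph{Step 2: invariance.} Replacing $w$ by $Fw$ replaces $y$ by $F'y$, where $F'=w_0Fw_0^{-1}$. The operator $F'$ commutes with the $\langle b\rangle$ and with functions of $\nu$, so $(F'y)^\natural=F'(y^\natural)$. On $U_t$-invariants $F'$ is $[U_t\tau U_t]$, whose adjoint under Poincar\'e duality is $[U_t\tau^{-1}U_t]$. Since $\nu_2(\tau)=1$, Lemma \ref{lem:eis} gives ${}_c\!\Ev\circ F={}_c\!\Ev$.

\emph{Step 3: values.} Let $w$ be the image in $\tilde H$ of $\mathrm{cl}(W_i^p\otimes W)\otimes v(x^{a-j})$. After enlarging $L$ and scaling, we may assume that the class, the vector and $\mathrm{br}_j$ are integral. We have $\langle b\rangle w=\eta(b)b^jw$, so
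\[
y^\natural=\eta(\nu)^{-1}\nu^{-j}\,y=(\hat\eta\circ\nu_1)\,\nu^{-j}\,y .
\]
Moreover $y$ is the contraction of $\iota^*\mathrm{cl}(W_i^p\otimes w_0W)$ with $\mathrm{br}_j(\epsilon_j)$. Take $t\ge r$. By \eqref{eq:kings}, $\Ev_{i,r}(w)$ is the reduction modulo $p^r$ of the $i$th term of $\mathcal P_{\eta,j}(W)$, formed with ${}_c\!\Eis^j$. The sum of these terms does not depend on $t$. Letting $r\to\infty$ and applying Theorem \ref{thm:LW} and Lemma \ref{lem:torus}, we find
\[
{}_c\!\Ev\big(W\otimes v(x^{a-j})\big)=\big(c^2-c^{-j}(\eta\eta_2)(c)^{-1}\big)\,\cI_{\eta,j}\big(Y(W,\eta,s,0)\big).
\]

\emph{Step 4: removing $c$.} The first factor on the right is the eigenvalue of $\Theta=c^2-\eta_2(c)^{-1}\langle c\rangle^{-1}$ on $W\otimes v(x^{a-j})$. The element $\Theta$ lies in the local ring $\cO[[1+p\Zp]]$. This ring acts continuously on $B^Q$ and commutes with $F$. The image of $\Theta$ in the residue field is $1-\eta_2(c)^{-1}$, which is non-zero because $\eta_2(c)$ is a non-trivial root of unity of order prime to $p$. So $\Theta$ is a unit, and $\Ev={}_c\!\Ev\circ\Theta^{-1}$ has the required properties.
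\end{proof}

\subsection{Congruences between twists}

\begin{proof}[Proof of Theorem C]
Restriction of Whittaker functions to $\iota(\GL_2(\Qp),1)$ is injective. Its image contains every smooth $(N,\be)$-equivariant function of compact support modulo $N$ \cite{BZ}. Let $W_0\in\Pi_p$ be the vector whose restriction is supported on $N\,\GL_2(\Zp)$ and equals $1$ on $\GL_2(\Zp)$. By injectivity, $W_0$ is fixed by $\iota(\GL_2(\Zp),1)$ and by $N_2(\Zp)$.

On the functions on $\Zp^\times$ that are polynomial of degree at most $a$ on each class modulo $p^n$, define a linear form by
\[
\mu_n\Big(\one_{b+p^n\Zp}\cdot f\Big(\frac{x-b}{p^n}\Big)\Big)=\Ev\Big(n_{12}(b)F^n\big(W_0\otimes v(f)\big)\Big).
\]
By \eqref{eq:comm} and \eqref{eq:vf}, this does not depend on the representative $b$. The operators $n_{12}(b)F^n$ have norm at most one, and the vectors $W_0\otimes v(f)$ lie in a fixed finite-dimensional space. So $\mu_n$ is bounded for the supremum norm, uniformly in $n$. By the Hahn--Banach theorem it extends to a measure of the same norm. Put $\vartheta_n=x^a\mu_n$.

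If $\eta$ has conductor $p^n$, then by \eqref{eq:vf}
\[
\mu_n(\eta^{-1}x^{a-j})=p^{na}\Ev\big(W\otimes v(x^{a-j})\big),\qquad W=\sum_{b\in(\Z/p^n)^\times}\eta^{-1}(b)\,n_{12}(b)F^nW_0 .
\]
The vector $W$ has type $\eta$, and
\[
W(\diag(t_1t_2,t_2,1))=p^n\,\one_{\Zp^\times}(p^nt_1)\,\one_{\Zp^\times}(t_2)\sum_b\eta^{-1}(b)\be(bt_1).
\]
Hence $Y(W,\eta,s,s')=G(\eta^{-1})p^{ns}$, and Theorem \ref{thm:ev} gives the formula.
\end{proof}

\subsection{Tempered distributions}

Theorem \ref{thm:ev} contains the main theorem of \cite{DR}, without the regularity assumption. We give the deduction because it fixes the normalisation of $L_p^-$ and is used again below.

\begin{proposition}\label{prop:small}
Let $\chi\times\sigma'$ be a $P_1$-refinement with $\chi$ unramified and $h<a+1$. There is a unique distribution $L_p^-$ of order $h$ on $\Zp^\times$ such that
\[
\int_{\Zp^\times}\eta^{-1}(x)x^{-j}\,dL_p^-(x)=\cI_{\eta,j}(e_p(\eta,s))\qquad\text{for all $\eta$ and }0\le j\le a .
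\]
\end{proposition}

\begin{proof}
Let $e\in\varrho$ be the vector whose Kirillov function for the $\GL_2$-factor is $\one_{\Zp^\times}$. For $\phi\in C_c^\infty(\Qp)$, define $\tilde\phi$ on $N_1$ by $\tilde\phi(n_{12}(x)n_{13}(y))=\phi(-x)\one_{\Zp}(y)$, and put $W_\phi=\cJ([\tilde\phi,e])$. By \eqref{eq:levi} and Lemma \ref{lem:jacquet}, $W_\phi$ is fixed by $Q$ and
\[
W_\phi(\diag(t_1t_2,t_2,1))=\chi(t_1)|t_1|\hat\phi(t_1)\one_{\Zp^\times}(t_2).
\]
So $W_{\phi_\eta}$ has type $\eta$ and $Y(W_{\phi_\eta},\eta,s,s')=e_p(\eta,s)$, by \eqref{eq:ep}.

Let $LP$ be the space of compactly supported functions on $\Qp$ that are locally polynomial of degree at most $a$. Define $w:LP\to B^Q$ by $w(\phi f)=W_\phi\otimes v(f)$. With $\alpha=p^{a+1}\chi(p)$, equations \eqref{eq:vf} and \eqref{eq:levi} give
\[
n_{12}(b)F^n\,w(g)=\alpha^n\,w\Big(g\Big(\frac{x-b}{p^n}\Big)\Big),\qquad g\in LP .
\]
Thus $\mu=\Ev\circ w$ is $O(p^{nh})$ on the functions $\one_{b+p^n\Zp}((x-b)/p^n)^k$ with $k\le a$. By the theorem of Amice--V\'elu and Vi\v{s}ik \cite[Th.~II.3.2]{Col1}, its restriction to $\Zp^\times$ extends uniquely to a distribution of order $h$. Put $L_p^-=x^a\mu|_{\Zp^\times}$. The interpolation formula follows from Theorem \ref{thm:ev}. Uniqueness holds because the $\eta^{-1}x^{a-j}$ span the elements of $LP$ supported on $\Zp^\times$.
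\end{proof}

\section{Banach representations of $\GL_2(\Qp)$}\label{sec:gl2}

In this section Banach representations are admissible and unitary. An absolutely irreducible one is \emph{ordinary} if it is a subquotient of the continuous induction of a unitary character of a Borel subgroup. We write $\tau$, $\langle b\rangle$ and $n_{12}(b)$ also for the corresponding elements of $\GL_2(\Qp)$.

\subsection{The $p$-adic local Langlands correspondence}

There is a bijection $V\mapsto\bB(V)$ from absolutely irreducible two-dimensional representations of $\mathrm{Gal}(\overline\Q_p/\Qp)$ to absolutely irreducible non-ordinary Banach representations. If $\bB(V)$ has non-zero locally algebraic vectors, then $V$ is de Rham \cite{Col3,CDP}.

Let $D$ be the \'etale $(\varphi,\Gamma)$-module of a lattice in $V$, with variable $X$, and let $D^\natural\subset D$ be its minimal $\psi$-stable treillis. Our normalisation of the bijection is the one for which
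\begin{equation}\label{eq:dual}
\bB(V)^*\cong\big(\varprojlim_\psi D^\natural\big)[1/p],
\end{equation}
where $\tau^{-1}$, $\langle b\rangle$ and $n_{12}(b)$, for $b\in\Zp$, act on the zeroth coordinate through $\psi$, the group $\Gamma\cong\Zp^\times$, and $(1+X)^b$ respectively. This isomorphism respects the weak topologies, and $\bB(V)$ is topologically irreducible under the upper triangular Borel subgroup \cite{Col2,Col3,CD}. Since $V$ is absolutely irreducible of dimension two, taking $\tau$-invariants gives
\begin{equation}\label{eq:iw}
(\bB(V)^*)^{\tau=1}=D^{\psi=1}[1/p]=\HIw(\Qp,V),
\end{equation}
and this module is free of rank two over $\Lambda=\cO[[\Zp^\times]][1/p]$.

\subsection{A criterion for irreducibility}

We use the following results of Pa\v{s}k\={u}nas \cite{Pa} and, for all $p$, of Pa\v{s}k\={u}nas--Tung \cite[\S1]{PT}. Fix a central character.
\begin{enumerate}
\item[(a)] Every Banach representation is a finite direct sum of representations belonging to single blocks $\mathfrak B$. On those belonging to $\mathfrak B$ there is an exact faithful functor to finitely generated modules over a ring $E_{\mathfrak B}[1/p]$. The centre $Z_{\mathfrak B}$ of $E_{\mathfrak B}$ acts on these representations, compatibly with the functor.
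\item[(b)] The ring $E_{\mathfrak B}$ is a finitely generated $Z_{\mathfrak B}$-module.
\item[(c)] The finite length representations with all irreducible subquotients isomorphic to $\bB(V)$ form a direct factor of the category of finite length representations. This factor is anti-equivalent to the category of finite length modules over the fixed-determinant deformation ring of $V$.
\end{enumerate}

\begin{lemma}\label{lem:schur}
Let $\cE$ be a Banach representation with a central character and with $\End_{\GL_2(\Qp)}(\cE)=L$. Then $\cE$ has finite length. If it has a quotient $\bB(V)$, then $\cE\cong\bB(V)$.
\end{lemma}

\begin{proof}
Since $\cE$ is indecomposable, it belongs to one block, and $Z_{\mathfrak B}$ acts on it through $L$. By (b), the module attached to $\cE$ in (a) is finite-dimensional over $L$. So $\cE$ has finite length. If it has a quotient $\bB(V)$, then it lies in the factor described in (c). It therefore corresponds to a module, over a commutative local ring with residue field $L$, whose endomorphism ring is $L$. The maximal ideal must act on this module by zero, so the module is one-dimensional.
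\end{proof}

\section{The $p$-adic $L$-function}\label{sec:zeta}

From now on $\Pi$ satisfies the hypotheses of Theorem A. We apply Lemma \ref{lem:jacquet} to $\varrho=\pi^\infty\boxtimes\theta|\cdot|$, with $\mathrm{wh}(\xi)=\xi(1)$, and put $I=\Ind_{\bar P_2}^G\varrho$. We extend $\pi$ to the representation $\varrho\otimes(\Sym^a\boxtimes z^{-a})$ of $M_2$. The element $\diag(b,b,1)$ acts on it by $\omega_\sigma(b)|b|^{-1}b^a$, and the centre of $G$ acts by $\hat\omega_p$. So near-ordinarity says exactly that the centre of $M_2$ acts on $\pi$ by a unitary character.

\subsection{The ordinary part}

We recall Emerton's functor of ordinary parts \cite[Theorems 3.4.8 and 4.4.6]{Em10}. The space $\Ord(B)=\Ord_{P_2}(B)$ is an admissible unitary representation of $M_2$. It has a canonical lifting map $\Ord(B)\to B^{N_2(\Zp)}$. This map intertwines the action of
\[
M_2^+=\{m\in M_2:mN_2(\Zp)m^{-1}\subset N_2(\Zp)\}
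\]
with its Hecke action. It is bijective on eigenspaces for unitary characters of the centre of $M_2$. Moreover, there is a continuous $G(\Qp)$-equivariant map
\[
\mathrm{ad}:\big(\Ind_{\bar P_2}^G\Ord(B)\big)^{\mathrm{cont}}\longrightarrow B
\]
which sends $[\one_{N_2(\Zp)},e]$ to the canonical lift of $e$.

Any $M_2$-equivariant map $\kappa:\pi\to\Ord(B)$ now gives a $G(\Qp)$-equivariant map
\[
\tilde\kappa:I\otimes V_\lambda\to B,\qquad S\otimes v\longmapsto\mathrm{ad}\Big(g\mapsto\kappa\big(S(g)\otimes(gv)|_{M_2}\big)\Big).
\]

\begin{lemma}\label{lem:mult}
The space $\Hom_{M_2}(\pi,\Ord(B))$ is one-dimensional. It has a basis $\kappa_0$ with $\tilde\kappa_0=\cJ\otimes1$.
\end{lemma}

\begin{proof}
For $v\in V_\lambda^{N_2}$, the vector $\tilde\kappa([\one_{N_2(\Zp)},\xi]\otimes v)$ is the canonical lift of $\kappa(\xi\otimes v|_{M_2})$. So $\kappa\mapsto\tilde\kappa$ is injective. By Lemmas \ref{lem:jacquet} and \ref{lem:B}, its target is the line spanned by $\cJ\otimes1$.

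It remains to find a non-zero $\kappa$. Consider the map
\[
\pi\to B^{N_2(\Zp)},\qquad\xi\otimes v|_{M_2}\mapsto\cJ([\one_{N_2(\Zp)},\xi])\otimes v\qquad(v\in V_\lambda^{N_2}).
\]
It is non-zero by Lemma \ref{lem:jacquet}, and it is equivariant for the Hecke action of $M_2^+$ by \eqref{eq:levi}. The central character of $\pi$ is unitary, so the map factors through $\Ord(B)$. The resulting map is $M_2$-equivariant, because $M_2^+$ and the centre generate $M_2$.
\end{proof}

We regard $\pi$ as a subspace of $\Ord(B)$ through $\kappa_0$, and let $\cE$ be its closure.

\begin{proposition}\label{prop:irr}
After enlarging $L$, we have $\cE\cong\bB(V)$ for an absolutely irreducible de Rham representation $V$.
\end{proposition}

\begin{proof}
The centre of $M_2$ acts on $\cE$ by a character, so $\cE$ is admissible as a representation of $\GL_2(\Qp)$. An endomorphism of $\cE$ is determined by its restriction to $\pi$. By Lemma \ref{lem:mult} it is a scalar, and this remains true after enlarging $L$. By Lemma \ref{lem:schur}, $\cE$ has finite length, so we may assume that it has an absolutely irreducible quotient $\cE'$. Since $\pi$ is irreducible and dense in $\cE$, it embeds in $\cE'$. By Lemma \ref{lem:schur} again, it suffices to show that $\cE'$ is not ordinary.

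Suppose that it is. Being infinite-dimensional, $\cE'$ is either an irreducible continuous induction of a unitary character $\delta$ of the lower triangular Borel subgroup, or the Steinberg quotient of a reducible one. Since $\cE'$ contains $\pi$, we have
\[
\delta(\diag(t_1,t_2))=t_1^a\,\delta_1(t_1)\,\delta_2(t_2)
\]
with $\delta_1,\delta_2$ smooth, $v_p(\delta_1(p))=-a$ and $v_p(\delta_2(p))=0$. The locally algebraic vectors of $\cE'$ are the tensor product of $\Sym^a$ with the smooth induction of $\delta_1\boxtimes\delta_2$, respectively with its Steinberg quotient. This smooth induction is reducible only if $\delta_1/\delta_2$ is $1$ or $|\cdot|^{-2}$. The valuations exclude the second possibility, and the first forces $a=0$ and is the Steinberg case.

In every case, then, $\pi^\infty$ is a quotient of the smooth induction of $\delta_1\boxtimes\delta_2$. So $\Pi_p$ is a quotient of the induction of $\delta_1\boxtimes\delta_2\boxtimes\theta|\cdot|$ from the lower triangular Borel subgroup of $G$. By the second adjunction, $\Pi_p$ has a $P_1$-refinement with $\GL_1$-component $\delta_1|\cdot|$. Its normalised slope is $(a+1)-a-1=0$, contrary to hypothesis.
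\end{proof}

\subsection{The zeta element}

\begin{definition}
Define functions on $N_2(\Qp)$, in the coordinates $n=n_{13}(y)n_{23}(x)$, by
\[
\phi^\infty(n)=\omega_\sigma(x)\one_{\Zp^\times}(x)\one_{\Zp}(y),\qquad\phi(n)=x^a\phi^\infty(n).
\]
For $e\in\cE$ put
\[
\bz_\Pi(e)=\gamma(\omega_\sigma\hat\eta_{2,p},0)\cdot\Ev\big(\mathrm{ad}[\phi,e]\big).
\]
\end{definition}

\begin{lemma}
The linear form $\bz_\Pi$ is well defined, continuous and $\tau$-invariant. Hence $\bz_\Pi\in\HIw(\Qp,V)$.
\end{lemma}

\begin{proof}
The section $[\phi,e]$ is fixed by $n_{13}(\Zp)$. For $b\in\Zp^\times$, the element $\diag(b,b,1)$ multiplies $e$ by $\omega_\sigma(b)b^a$. By \eqref{eq:levi} it also replaces $(x,y)$ by $(x/b,y/b)$, which multiplies $\phi$ by the inverse of that scalar. So $\mathrm{ad}[\phi,e]$ lies in $B^Q$, and it depends continuously on $e$.

The element $\tau$ replaces $\one_{\Zp}(y)$ by $\one_{p\Zp}(y)$ and $e$ by $\tau e$. Summing over the translates by $n_{13}(y)$ gives $F[\phi,e]=[\phi,\tau e]$. So $\bz_\Pi\circ\tau=\bz_\Pi$ by Theorem \ref{thm:ev}, and \eqref{eq:iw} applies.
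\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\xi$ have type $\eta$, and put $W=\cJ([\phi^\infty,\xi])$. It has type $\eta$ by \eqref{eq:levi}. By \eqref{eq:restr} and Lemma \ref{lem:mult},
\[
\mathrm{ad}[\phi,\xi\otimes v_j]=\tilde\kappa_0\big([\phi^\infty,\xi]\otimes v(x^{a-j})\big)=W\otimes v(x^{a-j}).
\]
Put $g=\omega_\sigma\one_{\Zp^\times}$. Conjugation by $\diag(t_1t_2,t_2,1)$ scales the Haar measure of $N_2$ by $|t_1t_2^2|$. So \eqref{eq:levi} and Lemma \ref{lem:jacquet} give
\[
W(\diag(t_1t_2,t_2,1))=|t_1|\,\xi(t_1)\cdot\omega_\sigma(t_2)\,|t_2|\,\hat g(-t_2).
\]
By Tate's local functional equation,
\[
Y(W,\eta,s,s')=M(\xi,\eta,s)\int\hat g(-t)\,(\omega_\sigma\hat\eta_{2,p})(t)\,|t|^{s'}\,d^\times t=\frac{M(\xi,\eta,s)}{\gamma(\omega_\sigma\hat\eta_{2,p},s')}.
\]
The denominator is finite and non-zero at $s'=0$ by \eqref{eq:gammas}. Theorem \ref{thm:ev} now gives the interpolation formula.

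Suppose that $\eta$ is sufficiently ramified and $\omega\eta(-1)=1$. Then $L^{(p)}(\Pi\times\eta,0)=L(\Pi\times\eta,0)$. This critical value is non-zero by \cite{JS} and the functional equation. So
\begin{equation}\label{eq:nonzero}
\langle\bz_\Pi,\xi_\eta\otimes v_0\rangle\ne0 .
\end{equation}

We turn to uniqueness. The vectors $\xi\otimes v_j$ in the theorem span $\pi$ over $\overline\Q_p$, and $\pi$ is dense in $\bB(V)$. So the class is unique once the embedding is fixed. Suppose that $(V',\bz')$ is another solution with $V'\not\cong V$. The closure of the diagonal copy of $\pi$ in $\bB(V)\oplus\bB(V')$ is a subrepresentation with non-zero projection to both summands. Admissible Banach representations form an abelian category, and the summands are irreducible and non-isomorphic. So this closure is the whole sum. The continuous form $(\bz_\Pi,-\bz')$ vanishes on it, which contradicts \eqref{eq:nonzero}.
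\end{proof}

\subsection{Bounded measures and optimal growth}

\begin{proof}[Proof of Theorem B]
(1) The element $\langle b\rangle$ multiplies $\xi_\eta\otimes v_j$ by $\eta(b)b^j$. So for $m\in\Lambda$ and $y\in\HIw(\Qp,V)$ we have
\[
\langle my,\xi_\eta\otimes v_j\rangle=\langle y,\xi_\eta\otimes v_j\rangle\int\eta^{-1}x^{-j}\,dm .
\]
The same holds with any $\xi$ of type $\eta$ in place of $\xi_\eta$. Now apply Theorem A to $\xi_\eta$.

(2) Let $\chi$ be the $\GL_1$-component of the refinement, and put $\alpha=p^{a+1}\chi(p)$. By the geometric lemma applied to $I$, either $\chi=\theta$ or $\chi$ is the first component of a character in the normalised Jacquet module of $\sigma$. The first case would give $h=2a+2$, so the second holds. The Kirillov model of $\pi^\infty$ therefore contains $\chi\hat\phi$ for every $\phi\in C_c^\infty(\Qp)$.

Define $e:LP\to\pi$ by $e(\phi\,x^{a-j})=\chi\hat\phi\otimes v_j$. Its image is stable under the upper triangular Borel subgroup, and a direct calculation gives
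\begin{equation}\label{eq:scale}
n_{12}(b)\tau^n\,e(g)=\alpha^n\,e\Big(g\Big(\frac{x-b}{p^n}\Big)\Big).
\end{equation}
Let $y\in\HIw(\Qp,V)$. As in Proposition \ref{prop:small}, the restriction of $y\circ e$ to $\Zp^\times$ extends to a distribution $\mu_y$ of order $h$. Put $\Log(y)=x^a\mu_y$. Then
\[
\int\eta^{-1}x^{-j}\,d\Log(y)=\langle y,\chi\hat\phi_\eta\otimes v_j\rangle ,
\]
and these values determine $\Log(y)$. By the formula in (1), $\Log$ is $\Lambda$-linear. By Theorem A and \eqref{eq:ep}, $\Log(\bz_\Pi)=L_p^-$. So we may take $\ell^\bullet=\Log(\bz^\bullet)$.

(3) The components of weight space correspond to the characters of the torsion subgroup of $\Zp^\times$. Let $y$ be the projection of $\bz_\Pi$ to a component of sign $\omega(-1)$. It is non-zero by \eqref{eq:nonzero}. Suppose that $\Log(y)$, and hence $\mu_y$, has order $h'<h$. For $b\in\Zp^\times$ put
\[
y_{b,n}=(n_{12}(b)\tau^n)^{-1}y\in\bB(V)^* .
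\]
Fix $g\in LP$. For large $n$ the function $g((x-b)/p^n)$ is supported on $\Zp^\times$, and \eqref{eq:scale} gives
\[
\langle y_{b,n},e(g)\rangle=\alpha^n\int g\Big(\frac{x-b}{p^n}\Big)\,d\mu_y=O(p^{n(h'-h)}),
\]
uniformly in $b$. The subspace $e(LP)$ is non-zero and stable under the Borel subgroup, so it is dense in $\bB(V)$. The $y_{b,n}$ all have the same norm. Hence $y_{b,n}\to0$ weakly as $n\to\infty$, uniformly in $b$.

After scaling we may view $y$ as an element of $D^{\psi=1}$. By \eqref{eq:dual}, the elements $\psi^n((1+X)^{-b}y)$ tend to $0$ in the weak topology of $D$, uniformly in $b$. This topology has a basis of neighbourhoods of $0$ consisting of $\varphi$-stable $\cO[[X]]$-submodules. For every $n\ge1$ we have
\[
(1-\varphi)y=(1-\varphi\psi)y=\sum_{0<b<p^n,\ p\nmid b}(1+X)^b\,\varphi^n\psi^n\big((1+X)^{-b}y\big).
\]
So $(1-\varphi)y$ lies in each of these neighbourhoods, and is therefore zero. But $D^{\varphi=1}[1/p]$ is the space of invariants of $V$ under $\mathrm{Gal}(\overline\Q_p/\Qp(\mu_{p^\infty}))$. This vanishes, since $V$ is absolutely irreducible of dimension two. Thus $y=0$, a contradiction. Finally, $h>0$ by hypothesis, so $\Log(y)$ is unbounded.
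\end{proof}

\section{Duality and the right half of the critical strip}\label{sec:dual}

The functional equation exchanges the critical values $L(\Pi\times\eta^{-1},j+1)$ and $L(\Pi^\vee\times\eta,-j)$. Moreover $\Pi$ is $P_1$-nearly ordinary if and only if $\Pi^\vee$ is $P_2$-nearly ordinary, and conversely with $P_1$ and $P_2$ exchanged \cite[\S1.2]{LW}. As in \cite{LW,DR}, we therefore interpolate the right half for $\Pi$ by interpolating the left half for $\Pi^\vee$.

\begin{corollary}
Suppose that $\Pi$ is nearly ordinary for at least one of $P_1$ and $P_2$. Then the critical values in each half of the critical strip are interpolated by a bounded object that they determine uniquely: either a measure, or a class in the Iwasawa cohomology of a two-dimensional de Rham representation.
\end{corollary}

\begin{proof}
The hypothesis is unchanged on replacing $\Pi$ by $\Pi^\vee$, so it suffices to treat the left half. If $\Pi$ is $P_1$-nearly ordinary, use the measure of \cite{LW}. Otherwise use Theorem A.
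\end{proof}

\end{document}
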